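# A priori bounds for indefinite superlinear elliptic equations: analytic weights and shrinking cores

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that positive solutions of $-\Delta u=\lambda u+a(x)u^p$ are bounded a priori for every real-analytic weight $a\not\equiv0$, in every dimension $N\ge2$ and for every subcritical $p$. Nothing is assumed about the sign of $a$ or the singularities of its zero set. The statement fails for $C^\infty$ weights. We also answer a question of López-Gómez and Sampedro: for $N\ge3$ and subcritical $p>\frac{N+1}{N-1}$, the bounds fail for a continuous weight whose positivity set is a ball.

## 1. Introduction

Let $N\ge2$ and $1<p<p_S$, where $p_S=\frac{N+2}{N-2}$, or $p_S=\infty$ if $N=2$. Consider
$$-\Delta u=\lambda u+a(x)u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
For $a>0$ on $\overline\Omega$, Gidas and Spruck [GS] proved that the solutions are uniformly bounded. The study of this question for sign-changing $a$ began with Berestycki, Capuzzo-Dolcetta and Nirenberg. Write $\Omega_\pm=\{\pm a>0\}$. Bounds are known in the following cases.

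- $\nabla a\ne0$ on the nodal set, which lies inside $\Omega$. This was proved for $p<\frac{N+2}{N-1}$ in [BCN], and for $p<p_S$ by Chen and Li [CL].
- $\partial\Omega_+$ is smooth and $a$ behaves in $\Omega_+$ like $\operatorname{dist}(\cdot,\partial\Omega_+)^\gamma$. Amann and López-Gómez [AL] treat $p<\min\{p_S,\frac{N+1+\gamma}{N-1}\}$. Du and Li [DL] reach $p_S$, assuming power behaviour on both sides.
- $a$ is continuous, $\Omega_\pm$ are of class $C^2$, $\overline\Omega_+\subset\Omega$, and $p<\frac{N+1}{N-1}$. This is due to López-Gómez and Sampedro [LS]. They pose the open problem of reaching $p_S$ under these hypotheses when $N\ge3$.

These results, like the recent fully nonlinear version [RMV], require a smooth interface. Liouville theorems are also known for certain homogeneous weights [BCN, Lin]. For general degenerate zeros, however, the usual blow-up method fails because the limit problems have solutions. One example is $-\Delta v=(1-x_1^2)v^p$, a blow-up limit for $a=x_2^4-x_1^2$. See [Fö] for the same obstruction at the boundary.

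### New results

Let $U\subset\mathbb R^N$ be open, let $a,d\in C^\infty(U)$ with $\nabla d\neq0$ on $\{d=0\}$, and put $\Omega=\{d>0\}$. The choice $d\equiv1$ is allowed. Our hypothesis is:

**(A)** Near each point of $\{d\ge0\}$ there are $C^\infty$ coordinates in which each of $a,d$ is a positive smooth function times a nonzero real-analytic germ.

**Theorem 1.** *Assume (A) and $1<p<p_S$. For every $V\ge0$ and every compact $U'\subset U$ there is a constant $C$ such that each nonnegative $u\in C^1(\{d\ge0\})$ with*
$$|\Delta u+au^p|\le V(1+u+|\nabla u|)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\{d=0\}, \tag{2}$$
*satisfies $u\le C$ on $U'\cap\Omega$.*

*In particular, if $\Omega$ is a bounded domain with analytic boundary and $a\not\equiv0$ is analytic near $\overline\Omega$, then the solutions of (1) are bounded, uniformly for bounded $\lambda$.*

The nodal set may have arbitrary analytic singularities and may meet $\partial\Omega$ in any way. Hypothesis (A) also covers smooth weights on smooth domains whose zeros are interior and are regular or Morse critical points. It does not cover the fractional powers of [AL, DL].

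**Corollary.** *Let $P\ne0$ be a homogeneous polynomial and $1<p<p_S$. Then $-\Delta u=Pu^p$ has no positive classical solution in $\mathbb R^N$, and none in $\{x_N>0\}$ with zero boundary values.*

Indeed, Theorem 1 bounds $R^{(2+\deg P)/(p-1)}u(R\,\cdot)$ on the unit ball, uniformly as $R\to\infty$.

**Theorem 2.** *Let $\Omega\ni0$ be a smooth bounded domain and $\lambda=0$. In each case below there is a weight $a$ of the stated kind for which (1) has solutions $u_j$ with $\|u_j\|_\infty\to\infty$.*

*(a) $N\ge2$, $1<p<p_S$, and $a(x_1,x')=\kappa(x_1)-|x'|^2$ with $\kappa\in C^\infty(\mathbb R)$.*

*(b) $N\ge3$, $\frac{N+1}{N-1}<p<p_S$, and $a$ is continuous, positive in a given ball $D\Subset\Omega$, and negative outside $\overline D$.*

By (a), analyticity cannot be replaced by smoothness and finite order of vanishing. Part (b) answers the question of [LS] negatively and shows that their threshold is sharp. We do not treat the endpoint $p=\frac{N+1}{N-1}$.

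### Method

Both theorems grow out of the concentration phenomenon of Ackermann and Szulkin [AS]. When a focusing core inside a defocusing medium shrinks, the energy of solutions diverges and concentrates on the core, while a Keller–Osserman barrier bounds them elsewhere.

For Theorem 2 we put infinitely many such cores into one weight and use the barrier to decouple them.

For Theorem 1 we show that the energy of any large solution concentrates on small cores, where it scales as a negative power of the radius. Analyticity provides a vector field that inflates all cores at once (Section 4). This field may expand too slowly in directions along which $a$ is almost constant, but positivity of $u$ gives the resulting error a favourable sign (Section 3). The deformation therefore lowers the energy to first order, which is impossible for a solution.

We write $B_r=B(0,r)$ and $\mathbb B=\overline{B_1}$. The symbol $\approx$ means comparable up to constants.

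## 2. Proof of Theorem 2

We penalize in the manner of del Pino and Felmer [DF]. Let $B\subset\Omega$ be a ball meeting $\{a>0\}$ and put $\epsilon=\sup_Ba$. Let $k\ge0$ be a function with $a^+k^p\le1$ outside $B$. Define
$$f(x,t)=at_+^p\ \text{ in }B,\qquad f(x,t)=a^+\min(t_+,k)^p-a^-t_+^p\ \text{ outside }B .$$
Let $I$ be the energy functional of $-\Delta u=f(x,u)$ on $H^1_0(\Omega)$, and let $\|u\|=\|\nabla u\|_2$. With $C=C(\Omega,p)$,
$$(p+1)I(u)-I'(u)u\ge\tfrac{p-1}2\|u\|^2-C\|u\|,\qquad I(u)\ge\tfrac12\|u\|^2-C\epsilon\|u\|^{p+1}-C\|u\| .$$
The first inequality and subcriticality give the Palais–Smale condition. For small $\epsilon$, the second gives $I\ge\frac14\epsilon^{-2/p}$ on the sphere $\|u\|=\epsilon^{-1/p}$.

Fix a nonzero test function $\psi\ge0$ supported in $B\cap\{a>0\}$. The mountain pass theorem and the strong maximum principle give a positive critical point $u$ with
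$$\tfrac14\epsilon^{-2/p}\le I(u)\le\max_{t>0}I(t\psi),\qquad \|u\|^2\le C(1+I(u)). \tag{3}$$
If $u\le k$ on $\{a>0\}\setminus B$, then $u$ solves (1) and $I(u)=(\frac12-\frac1{p+1})\int au^{p+1}$. It therefore suffices to verify this condition for one weight and a sequence of balls with $\epsilon\to0$.

**Part (a).** For large $i$ let $\mathcal B_i=B((2^{-i},0),2^{-i-2})$, and let $I_i$ be its projection to the $x_1$-axis. These intervals are disjoint. Choose a smooth $g\ge0$ vanishing exactly at $0$ and at the points $2^{-i}$. Put
$$2\delta_i=\inf\{g(x_1)+|x'|^2:\ x_1\in I_i,\ x\notin\tfrac12\mathcal B_i\}>0 .$$
By the Keller–Osserman estimate, every nonnegative solution of $\Delta u\ge\delta_iu^p$ in $\mathcal B_i\setminus\frac12\mathcal B_i$ is at most some constant $K_i$ on $\partial(\frac34\mathcal B_i)$.

Take $\chi_i\in C_c^\infty(I_i,[0,1])$ with $\chi_i(2^{-i})=1$, and put $\kappa=-g+\sum\epsilon_i\chi_i$. Here $0<\epsilon_i\le\min\{\delta_i,(K_i+1)^{-p}\}$, and $\epsilon_i\to0$ so fast that $\kappa$ is smooth. Then $\{a>0\}\subset\bigcup\frac12\mathcal B_i$, and $a\le-\delta_i$ on $\mathcal B_i\setminus\frac12\mathcal B_i$.

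Use $B=\mathcal B_j$, with $k=K_i+1$ on $\mathcal B_i$ for $i\ne j$. For such $i$ we have $u\le K_i$ on $\partial(\frac34\mathcal B_i)$ and $-\Delta u\le1$ inside. Hence $u\le K_i+1$ in $\frac34\mathcal B_i$, as required.

**Part (b).** Choose $\gamma>0$ with $\beta=\frac{2+\gamma}{p-1}<N-1$. Let $\delta(x)=\operatorname{dist}(x,\partial D)$ and set $a=-\delta^\gamma$ outside $D$.

We first build a barrier. Given $z\in\partial D$, use coordinates with $z=0$ and $D\subset\{x_N>0\}$. The first Dirichlet eigenvalue of a hemisphere is $N-1>\beta(\beta+2-N)$. Take the first eigenfunction of a slightly larger cap, and extend it from a neighbourhood of the closed hemisphere to a smooth positive function $\omega$ on the sphere. Put $W_z=K|x|^{-\beta}\omega(x/|x|)$.

On some cone $\{x_N\ge-c|x|\}$ we have $-\Delta W_z\ge cK|x|^{-\beta-2}$. Outside this cone, $a^-W_z^p\ge cK^p|x|^{-\beta-2}$. So for all large $K$,
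$$-\Delta W_z+a^-W_z^p\ge1\quad\text{in }\Omega\setminus\{z\}. \tag{4}$$

Choose points $z_j\in\partial D$ with $d_j=\inf_{i\ne j}|z_i-z_j|>0$, and let $\nu_j$ be the inner normals. For small $r_j<d_j/10$ put $x_j=z_j+2r_j\nu_j$. Fix $0\not\equiv\chi\in C_c^\infty(B_1,[0,1])$ and define
$$a=c_0\delta^{\beta p}+\sum_jr_j^\gamma\,\chi\Big(\frac{x-x_j}{r_j}\Big)\quad\text{in }D,\qquad 0<c_0\le1 .$$
Use $B=B(x_j,r_j)$ and $k=W_{z_j}$. The condition $a^+k^p\le1$ outside $B$ holds for every $j$ provided that $c_0K^p$ and all the numbers $r_i^\gamma K^pd_i^{-\beta p}$ are small.

With $\psi=\chi((\cdot-x_j)/r_j)$, (3) gives $\|u\|^2\le Cr_j^{N-2-2\beta}$. Hence $v(y)=r_j^\beta u(z_j+r_jy)$, extended by zero, is bounded in $L^{2N/(N-2)}(\mathbb R^N)$ and satisfies $-\Delta v\le Cv^p+1$. Since $p<p_S$, Moser iteration gives $v\le C_1$, where $C_1$ is independent of $j$, $K$, $c_0$ and the $r_i$.

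Now fix $K$ so large that (4) holds and $K3^{-\beta}\min\omega\ge C_1$. Then fix $c_0$ and the $r_i$. We have $u\le W_{z_j}$ on $B(z_j,3r_j)\supset B$, and $-\Delta u+a^-u^p\le1$ elsewhere. Comparison with (4) gives $u\le W_{z_j}=k$. ∎

## 3. A sign for the stress in invariant directions

Throughout the rest of the paper, $p>1$. The next lemma says that, on average, a positive solution cannot be under compression in a direction in which its equation is invariant. The proof is in the spirit of Brock's continuous symmetrization [Br], but uses minima of translates.

**Lemma 3.** *Write $x=(t,y)\in\mathbb R\times\mathbb R^{N-1}$. Let $\mathcal H$ be $\mathbb R^N$ or an open half-space invariant under $t$-translations, and let $b=b(y)$ be a polynomial. Let $v$ be Lipschitz in $B_3$, zero outside $\mathcal H$, and a positive solution of $-\Delta v=bv^p$ in $B_3\cap\mathcal H$. Put $q=(|b|v^{p+1})^{1/2}$. Then for $\zeta\in C^2_c(B_1,[0,1])$, $0<L<\frac12$ and $K>0$,*
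$$\int\zeta^2\Big(v_t^2-\frac{|\nabla v|^2}2+\frac{bv^{p+1}}{p+1}\Big)\le C\int_{B_3}\Big[L(|\nabla v|^2+q^2)+v^2+|\nabla v|(|\nabla v|-Kq)_++\frac KLvq\Big],$$
*where $C$ depends only on $N$, $p$ and $\|\nabla\zeta\|_\infty$.*

*Proof.* Put $\phi=\zeta^2$, $P=\int_{B_3}(|\nabla v|^2+q^2)$ and
$$J(w)=\int\phi\Big(\frac{|\nabla w|^2}2-\frac{bw^{p+1}}{p+1}\Big).$$
The left side of the claimed inequality is $\int\phi v_t^2-J(v)$.

*Step 1: minima of translates.* Let $\epsilon=L/n$. For $0\le j\le n$ define on $B_2$
$$m_j(t,y)=\min_{|\tau|\le j\epsilon}v(t+\tau,y).$$
These functions are uniformly Lipschitz and satisfy $0\le m_j\le v$. They also satisfy $-\Delta m_j\ge bm_j^p$ weakly in $B_2\cap\mathcal H$. Indeed, this holds for minima of finitely many translates by Kato's inequality, and it passes to uniform limits.

For $j<n$ put $w_j^\pm=m_j(t\pm\epsilon,y)-m_{j+1}(t,y)\ge0$. Each $w_j^\pm$ is at most the integral of $|v_t|$ over an interval of length $2\epsilon$ at a fixed offset from $t$. Thus $w_j^\pm=O(\epsilon)$ and $\|w_j^\pm\|_{L^2(B_1)}\le2\epsilon P^{1/2}$. In this proof the $O$-terms may depend on $v,b,\zeta$.

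Expand $J$ about $m_{j+1}$ and test the supersolution inequality with $\phi w_j^\pm$:
$$J(m_j(\cdot\pm\epsilon))-J(m_{j+1})\ge\frac12\int\phi|\nabla w_j^\pm|^2-\int w_j^\pm\nabla\phi\cdot\nabla m_{j+1}-O(\epsilon^2).$$
Since $b$ is independent of $t$ and $\phi\in C^2$, the mean of $J(m_j(\cdot\pm\epsilon))$ over the two signs is $J(m_j)+O(\epsilon^2)$. Put
$$X=\max_j\|\zeta\nabla m_j\|_2,\qquad\Sigma_i=\frac14\sum_{j<i}\int\phi\big(|\partial_tw_j^+|^2+|\partial_tw_j^-|^2\big).$$
Summing over $j<i$ gives
$$J(m_i)+\Sigma_i\le J(v)+CLP^{1/2}X+O(\epsilon)\qquad(i\le n).$$
We have $J(v)\le P$ and $J(m_i)\ge\frac12\|\zeta\nabla m_i\|_2^2-P$. It follows that $X^2\le CP+O(\epsilon)$.

Testing the supersolution inequality for $m_n$ with $\phi m_n$ gives
$$J(m_n)\ge\big(\tfrac12-\tfrac1{p+1}\big)\|\zeta\nabla m_n\|_2^2-C\|v\|_2\|\zeta\nabla m_n\|_2\ge-C\|v\|_2^2.$$
Therefore
$$\limsup_{n\to\infty}\Sigma_n\le J(v)+CLP+C\int_{B_3}v^2. \tag{5}$$

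*Step 2: short level intervals.* Fix a line $y=\text{const}$ in $\mathcal H$ that meets $B_1$, and let $I$ be its intersection with $\overline{B_{5/2}}$. The function $v$ is analytic on $I$, and we may assume it is nonconstant there. Discard its finitely many critical values and its values at the ends of $I$.

For any other level $c$, call a component $(\alpha,\beta)$ of $I\cap\{v>c\}$ a *chord* if $v(\alpha)=v(\beta)=c$ and its half-length $s$ is less than $L$. Let $t_0$ be its midpoint, and put $p_1=v_t(\alpha)>0$ and $p_2=-v_t(\beta)>0$. The chords form finitely many smooth one-parameter families, along which
$$|ds|=\tfrac12(p_1^{-1}+p_2^{-1})\,|dc|.$$

Restrict to compact subfamilies, and consider a chord with $s=j\epsilon$. Near $t_0$, the function $m_j$ equals $v(t-s)$ for $t\le t_0$ and $v(t+s)$ for $t\ge t_0$. So for $|t-t_0|<\epsilon$,
$$\partial_t(w_j^+-w_j^-)=-(p_1+p_2)+o(1)$$
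uniformly as $n\to\infty$. For $j\ge1$ we have $m_{j+1}=\min_\pm m_j(\cdot\pm\epsilon)$, so $w_j^+w_j^-=0$. Hence this interval contributes to $\Sigma_n$, on the given line, at least
$$\tfrac\epsilon2\phi(t_0)(p_1+p_2)^2-o(\epsilon)\ge2\epsilon\,\phi(t_0)p_1p_2-o(\epsilon).$$
Distinct chords of equal length are disjoint, so these contributions add. They form Riemann sums for
$$\int2\phi(t_0)p_1p_2\,|ds|=\int\phi(t_0)(p_1+p_2)\,|dc|.$$

Let $G\subset B_1$ be the set of endpoints of chords, on all lines. Exhaust the families, change variables by $c=v(t)$, and apply Fatou's lemma in $y$. Since $|\phi(t_0)-\phi(t)|\le CL$ at an endpoint $t$, we obtain
$$\liminf_{n\to\infty}\Sigma_n\ge\int_G\phi v_t^2-CLP. \tag{6}$$

*Step 3: long level intervals.* A point of $I\cap B_1\setminus G$ at an undiscarded level $c$ is an endpoint of a component of $I\cap\{v>c\}$ of length at least $2L$. There are at most $|I\cap\{v>c\}|/L$ such points. The coarea formula on each line gives
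$$\int_{B_1\setminus G}q|v_t|\le\frac1L\int_{B_3}vq.$$
On $B_1\setminus G$ use $v_t^2\le Kq|v_t|+|\nabla v|(|\nabla v|-Kq)_+$. Combining this with (5) and (6) proves the lemma. ∎

## 4. A vector field that inflates all cores

Theorem 1 is local. After a translation and a dilation we may assume that a chart $\Phi$ as in (A) is defined near $\overline{B_2}$. We may also assume that $\Phi(\overline{B_2})\subset B_1$ and that the analytic factors are analytic near $\mathbb B$.

Write $\ell(t)=t\log(1/|t|)$, with $\ell(0)=0$. For $0<h<\frac13$ put $H=\log(1/h)$.

**Proposition 4.** *Let $\rho:B_1\to(0,1]$ be 1-Lipschitz with $\inf\rho>0$. There are a Lipschitz symmetric matrix field $S$ and a Lipschitz vector field $Y$ on $B_1$ such that, for $f\in\{a,d\}$,*
$$\rho I\le S\le CI,\qquad|\nabla S|\le C,\qquad|S\nabla f|\le C(|f|+\rho|\nabla f|), \tag{7}$$
$$|Y|\le Ch,\qquad|DY+\log S|\le CH,\qquad|Y\cdot\nabla f-\ell(f)|\le CH(|f|+\rho|\nabla f|). \tag{8}$$
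*The constant $C$ is independent of $\rho$ and $h$.*

The construction is related to the Lipschitz stratifications of Mostowski and Parusiński [Pa], but does not use them. "Definable" means globally subanalytic. We use three known results.

- **Definability** [DM]. Definable sets are closed under first-order constructions and admit definable choice. A definable map on an open set is $C^1$ on a definable open subset of full measure.
- **Uniformization and normal crossings** (Hironaka; see [BM, Theorem 0.1 and §4]). A compact subanalytic set is the image of a compact analytic manifold under an analytic map. One can arrange that each coordinate of this map is locally either zero or a monomial times a nonvanishing analytic function.
- **The finiteness principle** of Fefferman and Shvartsman [FS, Theorem 1.1]. Let $F$ map a metric space to nonempty compact convex subsets of $\mathbb R^N$. If the restriction of $F$ to every set of at most $2^N$ points has a $\lambda$-Lipschitz selection, then $F$ has a $C_N\lambda$-Lipschitz selection.

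**Lemma 5.** *Let $g_1,\dots,g_m$ be bounded definable $C^1$ functions on a bounded definable open set $O$. There is $C$ such that for every $x\in O$ and every $h$ there is a vector $\xi$ with*
$$|\xi|\le Ch,\qquad|\xi\cdot\nabla g_i(x)-\ell(g_i(x))|\le CH|g_i(x)|\quad\text{for all }i.$$

*Proof.* Uniformize the closure $\Gamma$ of the graph of $g=(g_i)$. Then $\Gamma$ is covered by finitely many images of cubes $[-1,1]^n$ under analytic maps $(\pi,\gamma)$. These maps send a neighbourhood of the cube into $\Gamma$, and each $\gamma_i$ is zero or a monomial $z^\alpha$ times a nonvanishing function.

Write $x=\pi(z)$. Near $z$ we have $\gamma=g\circ\pi$, because $g$ is continuous on the open set $O$. Put $\zeta_k=z_k\log_+(h/|z_k|)$ and $\xi=D\pi(z)\zeta$. Then $|\xi|\le Ch$ and $\xi\cdot\nabla g_i=\zeta\cdot\nabla\gamma_i$. This quantity vanishes if $\gamma_i(z)=0$. Otherwise
$$\frac{\zeta\cdot\nabla\gamma_i}{\gamma_i}=\sum_k\alpha_k\log_+\frac h{|z_k|}+O(1)=\log\frac1{|\gamma_i|}+O(H).\qquad∎$$

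**Lemma 6.** *There are compact symmetric convex sets $\sigma(x)\subset C\mathbb B$, $x\in B_2$, Lipschitz in the Hausdorff metric, such that $|\xi\cdot\nabla f(x)|\le C|f(x)|$ for $\xi\in\sigma(x)$ and $f\in\{a,d\}$. Moreover, for every $h$ there is a Borel field $Y_0$ such that, for $x\neq y$ in a set of full measure,*
$$|Y_0|\le Ch,\qquad|Y_0\cdot\nabla f-\ell(f)|\le CH|f|,$$
$$Y_0(y)-Y_0(x)-(y-x)\log\frac1{|y-x|}\in CH\big(\sigma(x)+|y-x|\,\mathbb B\big). \tag{9}$$

*Proof.* The conclusions survive multiplication of $f$ by a positive smooth function. They also survive the pullback $\sigma\mapsto D\Phi^{-1}\sigma\circ\Phi$, $Y_0\mapsto D\Phi^{-1}Y_0\circ\Phi$, which produces only an error $O(|x-y|)$ in (9). So it suffices to prove them on $B_1$, for two functions $f\not\equiv0$ analytic near $\mathbb B$.

Let $Q\subset B_1$ be the set where neither function vanishes. Put
$$F(x)=\{\xi:\ |\xi|_\infty\le1,\ |\xi\cdot\nabla f(x)|\le|f(x)|\text{ for both }f\}.$$
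Let $\sigma(x)$ be the set of values at $x$ of all 1-Lipschitz selections of $F$ on $B_1$. These sets are compact, symmetric and convex, and they are 1-Lipschitz in $x$.

*Claim. There are finitely many bounded definable $C^1$ functions $g_i$, including both $f$, on a definable open set $O\subset Q$ of full measure, such that*
$$|\xi\cdot\nabla g_i(x)|\le|g_i(x)|\ \text{ for all }i\quad\Longrightarrow\quad\xi\in C\sigma(x). \tag{10}$$

Let $n=2^N$. For a tuple $\mathbf y=(y_0,\dots,y_n)$ of distinct points of $Q$, define a norm on vectors $\boldsymbol\xi=(\xi_0,\dots,\xi_n)$ by
$$\mathcal N_{\mathbf y}(\boldsymbol\xi)=\max_{i\neq j,\ f}\Big\{|\xi_i|_\infty,\ \frac{|\xi_i\cdot\nabla f(y_i)|}{|f(y_i)|},\ \frac{|\xi_i-\xi_j|_\infty}{|y_i-y_j|}\Big\}.$$
Then put
$$\|\xi\|_x=\sup_{\mathbf y:\,y_0=x}\ \min_{\boldsymbol\xi:\,\xi_0=\xi}\mathcal N_{\mathbf y}(\boldsymbol\xi).$$
This is a norm. It is finite, as one sees by multiplying $\xi$ by a bump function supported near $x$.

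If $\|\xi\|_x\le1$, apply the finiteness principle on $Q$ with $F(x)$ replaced by $\{\xi\}$. Extending the selection by continuity shows that $\xi\in C\sigma(x)$.

Let $W(x)$ be the set of $\omega\in\mathbb R^N$ for which some tuple $\mathbf y$ with $y_0=x$ satisfies $|\omega\cdot\xi_0|\le\mathcal N_{\mathbf y}(\boldsymbol\xi)$ for all $\boldsymbol\xi$. By duality, $\|\xi\|_x=\sup_{\omega\in W(x)}\omega\cdot\xi$. In particular $W(x)$ is bounded and spans $\mathbb R^N$.

Choose definably $\omega_1(x),\dots,\omega_N(x)\in W(x)$ whose determinant is at least half the supremum of such determinants, together with corresponding tuples $\mathbf y^1(x),\dots,\mathbf y^N(x)$. By Cramer's rule, $\|\xi\|_x\le2\sum_l|\omega_l\cdot\xi|$. The maps $\mathbf y^l$ are $C^1$ on a definable open set $O$ of full measure.

Let the functions $g$ be the coordinates of all $y_i^l$ and all $y_i^l-y_j^l$, together with all $f\circ y^l_i$. If $\xi$ satisfies the hypothesis of (10), the chain rule gives $\mathcal N_{\mathbf y^l}(D\mathbf y^l\xi)\le1$. The zeroth component of $D\mathbf y^l\xi$ is $\xi$, so $|\omega_l\cdot\xi|\le1$. Thus $\|\xi\|_x\le2N$, which proves the claim.

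Let $Y_0(x)$ be the vector of least norm satisfying the conclusion of Lemma 5 for these $g_i$. Apply Lemma 5 again, on $O\times O$, to the functions $g_i(x)$, $g_i(y)$ and $y_k-x_k$. We obtain a pair $(\xi,\xi')$ with
$$\xi'-\xi=(y-x)\log\frac1{|y-x|}+O(H|y-x|).$$
By (10), $\xi-Y_0(x)\in CH\sigma(x)$ and $\xi'-Y_0(y)\in CH\sigma(y)$. Since $\sigma$ is Lipschitz, (9) follows. ∎

**Lemma 7.** *To each symmetric convex body $\mathcal K\subset\mathbb R^N$ one can assign a positive definite matrix $S(\mathcal K)$, Lipschitz in the Hausdorff metric, with $\mathcal K\subset S(\mathcal K)\mathbb B\subset C_N\mathcal K$.*

*Proof.* Let $h_{\mathcal K}$ be the support function and $G$ a standard Gaussian vector. The symmetric matrix
$$\mathcal S(\mathcal K)=\mathbb E\,[h_{\mathcal K}(G)(G\otimes G-I)]$$
is Lipschitz in $\mathcal K$. For $|v|=1$, integration by parts gives $\mathcal S(\mathcal K)v=\mathbb E[(G\cdot v)\nabla h_{\mathcal K}(G)]\in\mathcal K$.

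Convexity of $h_{\mathcal K}$ gives $v\cdot\mathcal S(\mathcal K)v\ge0$, with equality only if $\mathcal K\perp v$. This also holds for degenerate $\mathcal K$. By compactness and scaling,
$$v\cdot\mathcal S(\mathcal K)v\ge cw\qquad\text{whenever }\ wv/\sqrt N\in\mathcal K\subset w\mathbb B.$$

Let $w_j=\min_{\dim Z=j-1}\max_{\xi\in\mathcal K}\operatorname{dist}(\xi,Z)$, the minimum being over linear subspaces. The numbers $w_j$ are Lipschitz in $\mathcal K$, and hence so are the bodies $\mathcal K\cap w_j\mathbb B$. Put
$$S'=\sum_{j=1}^N\mathcal S(\mathcal K\cap w_j\mathbb B),$$
so that $S'\mathbb B\subset N\mathcal K$.

By John's theorem, $|\mathcal K|\approx\prod w_j$, and $\mathcal K\cap w_j\mathbb B$ contains a centred $j$-dimensional ball of radius $w_j/\sqrt N$. So the $j$-th largest eigenvalue of $S'$ is at least $cw_j$. The convex body $NS'^{-1}\mathcal K$ therefore contains $\mathbb B$ and has bounded volume, so it lies in $C\mathbb B$. A fixed multiple of $S'$ has the required properties. ∎

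*Proof of Proposition 4.* Put $S(x)=S(\sigma(x)+\rho(x)\mathbb B)$. Then (7) holds.

Let $Y_r=\chi_r*Y_0$, where $\chi_r=r^{-N}\chi(\cdot/r)$ and $\chi$ is a radial mollifier. We take its support so small that $Y_r$ is defined on $B_1$ for $r\le\sup|S|$. Fix $\Psi\in C_c^\infty(1,2)$ with $\int\Psi(t)\,dt/t=1$, and set
$$Y(x)=\int_0^\infty\Psi(S(x)/r)\,Y_r(x)\,\frac{dr}r.$$
Thus each eigencomponent of $Y_0$ is smoothed at the scale of its eigenvalue. The field $Y$ is Lipschitz and $|Y|\le Ch$. Note that $\int_0^\infty\Psi(S/r)\,dr/r=I$.

Fix a point $x$ at which (9) holds and $S$ is differentiable. Let $e_i$ be an orthonormal eigenbasis of $S(x)$, with eigenvalues $s_i$. We have $|e_i\cdot\xi|\le s_i$ for $\xi\in\sigma(x)$. Integrating (9) against $\chi_r$ and against $\nabla\chi_r$ gives, at $x$,
$$|e_i\cdot(Y_r-Y_0)|\le CH(s_i+r),\qquad\big|\nabla(e_i\cdot Y_r)-e_i\log\tfrac1r\big|\le CH\frac{s_i+r}r. \tag{11}$$
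In the first estimate the logarithmic term cancels because it is odd.

It follows that $|e_i\cdot(Y-Y_0)|\le CHs_i$, that is, $Y-Y_0\in CH\,S\mathbb B$. Together with (7), this proves the last inequality of (8) almost everywhere, and then everywhere by continuity.

For any partial derivative $\partial$,
$$\partial Y=\int\Psi(S/r)\,\partial Y_r\,\frac{dr}r+\int\partial[\Psi(S/r)]\,\big(Y_r(x)-Y_0(x)\big)\frac{dr}r.$$
By (11), the first integral contributes $-\log S+O(H)$ to $DY$. In the basis $(e_i)$, the Daleckii–Krein formula reads
$$\partial[\Psi(S/r)]_{ij}=\frac{\Psi(s_i/r)-\Psi(s_j/r)}{s_i-s_j}\,(\partial S)_{ij},$$
with a derivative in place of the quotient when $s_i=s_j$. The quotient is $O(1/\max(s_i,s_j))$, and it vanishes unless $r\in(s_i/2,s_i)\cup(s_j/2,s_j)$. By (11), the second integral is $O(H)$. ∎

## 5. Proof of Theorem 1

Keep the normalization of Section 4 and extend solutions by zero outside $\Omega$. It suffices to bound them on $B_{1/4}$.

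### 5.1 Cores and their energy

By (A) there is $k\ge1$ with $\sum_{|\alpha|\le k}|\partial^\alpha a|\ge c$ on $B_2$. For $0<r\le1$ define
$$A(x,r)=\sum_{|\alpha|\le k}r^{|\alpha|}|\partial^\alpha a(x)|,\qquad M=(r^2A)^{-1/(p-1)},\qquad\mathcal E=M^2r^{N-2}.$$
Then $cr^k\le A\le C$ and $|\nabla_{x,r}\log A|\le C/r$. So $A$, $M$ and $\mathcal E$ change by bounded factors when $x$ moves by $O(r)$ and $r$ changes by a bounded factor.

Subcriticality means that $\theta=\frac4{p-1}-(N-2)>0$. Since $A$ is nondecreasing in $r$,
$$\mathcal E(x,r)\ge cr^{-\theta},\qquad\mathcal E(x,t)\le(r/t)^\theta\mathcal E(x,r)\quad(r\le t\le1). \tag{12}$$
This is a quantitative form of the divergence of energy on shrinking cores.

For a solution $u$ of (2), define the continuous function
$$R(y)=\max\{r\in(0,1]:u(y)\le M(y,r)\}.$$

**Compactness.** Consider a sequence of solutions and of balls $B(x,4r)\subset B_1$, with $r\to0$ and $R\ge\delta r$ on these balls, for a fixed $\delta>0$. The rescaled functions $u(x+r\,\cdot)/M(x,r)$ are bounded by $C_\delta$ on $B_4$. By interior and boundary elliptic estimates, they are bounded in $C^{1,1/2}$ on the part of $\overline{B_3}$ in the rescaled domain. Along a subsequence:

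- the rescaled domains tend to a set $\mathcal H$, which is $\mathbb R^N$, a half-space, or empty;
- the weights $a(x+r\,\cdot)/A(x,r)$ tend in $C^1$ to a polynomial $b\ne0$;
- the rescaled solutions tend uniformly on $B_3$ to a function $v$, and their gradients converge boundedly almost everywhere.

The limit vanishes outside $\mathcal H$ and solves $-\Delta v=bv^p$ in $B_3\cap\mathcal H$. There it is either positive or identically zero.

Call $y\in\mathbb B$ a *core* if $R(y)\le R(z)+|y-z|$ for all $z\in\mathbb B$. If $y\in B_{0.9}$ is a core and $R(y)$ is small, then
$$\int_{B(y,R(y)/8)}|\nabla u|^2\ge c\,\mathcal E(y,R(y)). \tag{13}$$
Otherwise, compactness with $r=R(y)/8$ gives a limit that is constant on $B_1$ and has $v(0)>0$. This contradicts $b\ne0$.

### 5.2 Concentration on cores

Suppose that $\sup_{B_{1/4}}u\to\infty$ along a sequence of solutions. We omit the index. All limits and $o(\cdot)$ terms refer to this sequence.

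For any $x$ and $0<\delta\le1$, a minimizer of $R(y)/\delta+|x-y|$ over $\mathbb B$ is a core. Take $\delta=1$ and $x\in B_{1/4}$ with $R(x)\to0$. Then (12) and (13) show that $G(s)=\int_{B_s}|\nabla u|^2$ satisfies $G(\frac12)\to\infty$.

Start from $s=\frac12$ and replace $s$ by $s+5(\log G(s))^{-2}$ as long as this more than doubles $G$. The increments have sum $o(1)$ and $G(1)<\infty$, so the process stops at some $s<0.6$. Put
$$E=G(s)\to\infty,\qquad\Lambda=\log E,\qquad h=\Lambda^{-2},\qquad D_i=B_{s+ih}.$$
Then $\int_{D_5}|\nabla u|^2\le2E$, and $H=\log(1/h)=o(\Lambda)$.

Let $r_*=E^{-\epsilon_0}$, where $1/\epsilon_0=2+\frac{2(k+2)}{p-1}$. This choice gives $M(x,r_*)^2r_*^{-2}\le CE$. For fixed $0<\delta\le1$ define
$$\rho_\delta(x)=\min\Big\{\frac{r_*}\delta,\ \min_{y\in\mathbb B}\Big(\frac{R(y)}\delta+|x-y|\Big)\Big\},\qquad\rho=\rho_1,\qquad\mu=\frac{M(x,\rho)^2}{\rho^2}.$$
The functions $\rho_\delta$ are 1-Lipschitz, $\rho\le\rho_\delta\le\rho/\delta=o(h)$, and $\rho\le R$. Put $q=(|a|u^{p+1})^{1/2}$. The elliptic estimates above give, on $D_5$,
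$$1+|\nabla u|^2+u^2/\rho^2+q^2+A(x,\rho)u^{p+1}\le C\mu. \tag{14}$$

We shall use a Whitney cover for $\rho_\delta$. It consists of points $x_j$ and radii $r_j=\rho_\delta(x_j)/8$ such that the balls $B(x_j,r_j/2)$ cover $\mathbb R^N$ and the balls $B(x_j,4r_j)$ have overlap at most $C_N$. We keep only those that meet $D_2$. On $B(x_j,4r_j)$ we have $\rho_\delta\approx r_j$ and $\delta r_j\le\rho\le12r_j$. So compactness applies to these balls, and
$$\sum_j\mathcal E(x_j,r_j)\le C\int_{D_3}\mu. \tag{15}$$

**Lemma 8.**

*(i) $\int_{D_3}\mu\le CE$, and $\epsilon_0\Lambda\le\log(1/\rho)\le C\Lambda$ on $D_3$.*

*(ii) $\displaystyle\lim_{\delta\to0}\limsup\frac1E\int_{D_3}\frac{u^2}{\rho_\delta^2}=0$.*

*(iii) $\displaystyle\lim_{K\to\infty}\limsup\frac1E\int_{D_2}|\nabla u|(|\nabla u|-Kq)_+=0$.*

*Proof.* Among the cores in $D_4$ with $R<r_*$, take a maximal family $y_i$ for which the balls $B(y_i,R_i/8)$ are disjoint, where $R_i=R(y_i)$. By (13), $\sum\mathcal E(y_i,R_i)\le CE$.

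Let $x\in D_3$ with $\rho_\delta(x)<r_*/\delta$. A minimizer $y$ in the definition of $\rho_\delta(x)$ is a core in $D_4$ with $R(y)<r_*$. By maximality and the definition of a core, there is $i$ with
$$|R(y)-R_i|\le|y-y_i|\le(R(y)+R_i)/8.$$
Hence $\rho_\delta(x)\approx t_i(x):=R_i/\delta+|x-y_i|$. By (12),
$$\int_{D_3\cap\{\rho_\delta<r_*/\delta\}}\frac{\mathcal E(x,\rho_\delta)}{\rho_\delta^N}\le C\sum_i\mathcal E(y_i,R_i)\int_{\mathbb R^N}\frac{R_i^\theta}{t_i^{N+\theta}}\le C\delta^\theta E. \tag{16}$$

For $\delta=1$ the integrand is $\mu$, and where $\rho=r_*$ we have $\mu\le CE$. This gives the integral bound in (i). Where $\rho<r_*$ we have $\rho\ge cR_i\ge cE^{-1/\theta}$ by (12). This completes (i).

For (ii), let $\delta<\tau<1$. Where $\rho\le\tau\rho_\delta$ we have $u^2/\rho_\delta^2\le\tau^2\mu$. Elsewhere $\rho_\delta<r_*/\delta$ and $u\le C_\tau M(x,\rho_\delta)$. By (16) the integral is at most $(C\tau^2+C_\tau\delta^\theta)E$. Let $\delta\to0$ and then $\tau\to0$.

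For (iii), use the Whitney cover with $\delta=1$. By (15), it suffices to show that the rescaled integral over $B(x_j,r_j)$ tends to zero along any sequence of these balls on which $K\to\infty$. In a compactness limit, almost every point has $\nabla v=0$ or $|b|v^{p+1}>0$. Dominated convergence gives the claim. ∎

### 5.3 The Pohozaev identity

Take $S$ and $Y$ from Proposition 4, for the present $\rho$ and $h$. Let $\eta\in C_c^\infty(D_1,[0,1])$ equal $1$ on $D_0$, with $|\nabla\eta|\le C/h$. Define
$$T=\nabla u\otimes\nabla u-\Big(\frac{|\nabla u|^2}2-\frac{au^{p+1}}{p+1}\Big)I,\qquad\mathcal Q=\frac1\Lambda\log\frac S\rho.$$
By (7), (14) and Lemma 8(i), on $D_3$ we have
$$|T|\le C\mu,\qquad0\le\mathcal Q\le CI,\qquad|\nabla\mathcal Q|\le\frac C{\Lambda\rho}. \tag{17}$$

Apply the divergence theorem to $T\,\eta Y$:
$$\int_\Omega\Big[T:D(\eta Y)+\frac{u^{p+1}}{p+1}\,\eta Y\cdot\nabla a+(\Delta u+au^p)\,\eta Y\cdot\nabla u\Big]=\frac12\int_{\{d=0\}}\eta|\nabla u|^2\,Y\cdot\nu.$$
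The third term on the left is $O(E)$. So is the term containing $\nabla\eta$, because $|Y|\le Ch$.

On $\{d=0\}$, (8) gives $|Y\cdot\nu|\le CH\rho$. Both $\rho$ and $\mu$ are comparable to constants on each ball $B(x,\rho(x)/2)$. So the boundary term is $O(H\int_{D_2}\mu)=O(HE)$.

Write $A=A(x,\rho(x))$. Since $|a|+\rho|\nabla a|\le A$, (8) gives
$$DY=\log(1/\rho)\,I-\Lambda\mathcal Q+O(H),\qquad Y\cdot\nabla a=a\log(1/A)+O(HA).$$
Consequently
$$\Lambda\int\eta\,T:\mathcal Q=\int\eta\Big[\log\frac1\rho\,\operatorname{tr}T+\log\frac1A\,\frac{au^{p+1}}{p+1}\Big]+O(HE). \tag{18}$$

Let $\psi$ be $\log(1/\rho)$ or $\log(1/A)$. Then $|\psi|\le C\Lambda$ and $|\nabla(\eta\psi)|\le C/\rho$, because $\Lambda r_*/h\to0$. Testing (2) with $\eta\psi u$ and using (14) gives
$$\int\eta\psi\,au^{p+1}=\int\eta\psi|\nabla u|^2+O(E).$$
Put $c_p=\frac N{p+1}-\frac{N-2}2>0$. The right side of (18) is therefore
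$$\int\eta\Big[c_p\log\frac1\rho+\frac1{p+1}\log\frac1A\Big]|\nabla u|^2+O(HE)\ge c_p\epsilon_0\Lambda E-CHE.$$
Since $H=o(\Lambda)$,
$$\liminf\frac1E\int\eta\,T:\mathcal Q\ge c_p\epsilon_0>0. \tag{19}$$

### 5.4 The opposite inequality

Fix $\delta$, $K$ and $L<\frac12$, and use the Whitney cover for $\rho_\delta$. Take smooth $\zeta_j\ge0$ supported in $B(x_j,\frac34r_j)$, with $\zeta_j\le1$, $\sum\zeta_j^2=1$ on $D_1$, and $|D^m\zeta_j|\le C_mr_j^{-m}$. Only the balls meeting $D_1$ matter.

By (17), $\eta\mathcal Q$ has oscillation $o(1)$ on each $B(x_j,r_j)$, uniformly in $j$. In an eigenbasis of $S(x_j)$ write $(\eta\mathcal Q)(x_j)=\sum_l\gamma_{jl}\,e_{jl}\otimes e_{jl}$, where $0\le\gamma_{jl}\le C$. Then
$$\int\eta\,T:\mathcal Q=\sum_{j,l:\ \gamma_{jl}>\Lambda^{-1/2}}\gamma_{jl}\int\zeta_j^2\,T(e_{jl},e_{jl})+o(E). \tag{20}$$

Consider a term of this sum. Let $e=e_{jl}$ and let $s'$ be the corresponding eigenvalue of $S(x_j)$. Then $s'\ge\delta r_j\exp\sqrt\Lambda$. On $B(x_j,4r_j)$ we have $|Se-s'e|\le Cr_j$, so (7) gives
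$$s'|\partial_ef|\le C(|f|+r_j|\nabla f|)\qquad(f=a,d).$$
For $f=a$ this shows that $r_j|\partial_ea|/A(x_j,r_j)\to0$. For $f=d$ it shows that $\partial_ed\to0$ if the ball meets $\{d=0\}$.

Thus, in every compactness limit of such terms, both $b$ and $\mathcal H$ are invariant in the limiting direction $e$. Lemma 3 applies to that limit, its conclusion being trivial if $v\equiv0$. All integrals in Lemma 3 pass to the limit. Arguing by subsequences and scaling back, we obtain, uniformly over the terms of (20),
$$\int\zeta_j^2\,T(e,e)\le C\int_{B(x_j,3r_j)}\Big[L\mu+\frac{u^2}{\rho_\delta^2}+|\nabla u|(|\nabla u|-Kq)_++\frac KL\frac{uq}{\rho_\delta}\Big]+o(1)\,\mathcal E(x_j,r_j).$$
Here $C$ is independent of $\delta$, $K$ and $L$.

Sum over $j$ and $l$, using bounded overlap, (15), Lemma 8(i) and the Cauchy–Schwarz inequality. Let $\omega_1(\delta)$ and $\omega_2(K)$ denote the upper limits in Lemma 8(ii) and (iii). We get
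$$\limsup\frac1E\int\eta\,T:\mathcal Q\le C\Big(L+\omega_1(\delta)+\omega_2(K)+\frac KL\,\omega_1(\delta)^{1/2}\Big).$$
Let $\delta\to0$, then $K\to\infty$ and $L\to0$. The right side tends to $0$, contradicting (19). This proves Theorem 1. ∎
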